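\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\swapnumbers
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbF}{{\mathbb F}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\del}{{\delta}}
\newcommand{\ka}{{\kappa}}
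\newcommand{\sig}{{\sigma}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\disc}{\operatorname{disc}}

\begin{document}
\title[Average $\ell$-torsion of class groups]{An $\ell^{-2/3}$ power saving for the average $\ell$-torsion of class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}\noindent
We will show that the sizes $h_\ell(K)$ of the $\ell$-torsion subgroups of the class groups of quadratic fields satisfy
\[
\sum_{D_K\leq X}h_\ell(K)\ll_{\ell,\ve}X^{\frac32-\del_\ell+\ve},\qquad \del_\ell\sim 2^{-4/3}\ell^{-2/3}\quad(\ell\to\infty),
\]
where $D_K$ is the absolute discriminant. The previously known savings over the trivial exponent $\frac32$, including those which rely on the generalized Riemann hypothesis, are of order $1/\ell$. We will also obtain a saving of order $\ell^{-2/3}$ for cubic, quartic and quintic $S_d$-fields ordered by discriminant, and for a class of polynomial families of fields of arbitrary degree, which contains the fields generated by the integer polynomials of bounded height. All the results are unconditional. As applications we improve the upper bounds on the number of dihedral fields of large prime degree, and we show that for every $A$ the class group of almost every imaginary quadratic field has exponent larger than $A\log D_K$.
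\end{abstract}
\maketitle

\section{Introduction}
Let $K$ be a number field of degree $d$ and absolute discriminant $D_K$, and let $h_\ell(K)=|\Cl_K[\ell]|$ be the number of its ideal classes whose order divides $\ell$. The class number formula yields the ``trivial" bound
\begin{equation}\label{Trivial}
h_\ell(K)\leq|\Cl_K|\ll_{d,\ve}D_K^{\frac12+\ve},
\end{equation}
while the $\ell$-torsion conjecture (see \cite{Du}) asserts that $h_\ell(K)\ll_{d,\ell,\ve}D_K^\ve$. For quadratic fields and odd $\ell$ the heuristics of Cohen and Lenstra \cite{CL} predict that $h_\ell(K)$ is even bounded on average, which for $\ell=3$ is a theorem of Davenport and Heilbronn \cite{DH}.

For general $\ell$ the basic tool is due to Ellenberg and Venkatesh \cite{EV}. Under the generalized Riemann hypothesis (GRH) they replaced the exponent $\frac12$ in (\ref{Trivial}) by $\frac12-\frac1{2\ell(d-1)}$ (see \cite{FSW} for the recent use of the quasi-Riemann hypothesis in this context). Stronger results are available on average. Let $\cF_d(X)$ be the set of isomorphism classes of fields of degree $d$ with $D_K\leq X$ whose normal closure has Galois group $S_d$. For $2\leq d\leq5$ this set has $\asymp X$ elements, and the problem is to prove that
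\begin{equation}\label{Saving}
\sum_{K\in\cF_d(X)}h_\ell(K)\ll_{\ell,\ve}X^{\frac32-\del+\ve}
\end{equation}
with $\del$ as close as possible to the conjectured value $\frac12$. Estimates of this kind were developed in \cite{So}, \cite{HBP}, \cite{EPW}, \cite{PTW}, \cite{Wi} and \cite{FW}. The best values which we know of for general $\ell$ are $\del=\frac1{\ell(d-1)+1}$, obtained by Koymans and Thorner \cite{KT}, and
\begin{equation}\label{Record}
\del=\frac3{2\ell+2}\qquad(d=2,\ \ell\geq5\text{ prime}),
\end{equation}
obtained by Heath-Brown and Pierce \cite{HBP} for imaginary fields and by Chan and Koymans \cite{CK} for real ones.

All of these savings are $O(1/\ell)$, and for a common reason. In order to save a factor $Y$ one has to know that for most pairs $\fp,\fq$ of prime ideals of norm at most $Y$ the ideal $(\fp\fq^{-1})^\ell$ has no generator of height $O(Y^\ell)$. Such generators are either excluded by a lower bound for heights or counted (as proposed in \cite{El}), and the available estimates give nothing once $Y^\ell$ exceeds a fixed power of $X$. To the best of our knowledge it was not known for any of the above families, even under GRH, whether (\ref{Saving}) holds with $\ell\del\to\infty$.

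In this paper we will answer this question affirmatively, by proving (\ref{Saving}) with $\del\gg\ell^{-2/3}$ for $d=2,3,4,5$. For quadratic fields our exponent is explicit, and it improves on (\ref{Record}) for all primes $\ell\geq53$. We will also prove a similar estimate for polynomial families of fields of any degree. The $\ell$-torsion conjecture itself remains open, and our method gives nothing new for small $\ell$ or for an individual field.

The main step is a bound for the number of fields in which $(\fp\fq^{-1})^\ell$ has a small generator, which remains nontrivial when $Y^\ell$ is an arbitrarily large power of $X$. We fix the rational primes $p,q$ below $\fp,\fq$ and move the field along a short arithmetic progression whose difference is a high power of $pq$. The prime ideals then vary $p$-adically and $q$-adically analytically, and this allows us to construct a single polynomial in the parameter of the progression whose values are rational multiples of all the generators.

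The closest earlier work, as far as the method is concerned, is that of Diao \cite{Di}. Building on the approximate determinant method of Heath-Brown \cite{HB2} and Reuss \cite{Re}, he showed that the fundamental solution of Pell's equation $t^2-Du^2=1$ is at most $D^A$ for only $O(X^{1-c/A^2})$ nonsquare $D\leq X$ (where $A\geq3$ is fixed). He uses auxiliary equations which are linear in the large variables and have high degree in the small ones. Our Proposition \ref{Main prop} can be viewed as a non-archimedean counterpart of this estimate, valid in every degree, and its proof does not use his results. Auxiliary polynomials attached to residue classes go back to \cite{HB1}, and taking a large degree in order to make boundary terms negligible is familiar from the theory of moving targets \cite{St}. The use of polynomial families of ideals for proving that specialized classes are nontrivial appears in \cite{Sol} and \cite{Gi}.

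Applications to the fields generated by polynomials of bounded height, to dihedral fields and to exponents of class groups are given in Section \ref{Applications}.

\section{Average torsion in families of number fields}\label{Sec main}
\subsection{Preliminaries}
Our setup consists of integers $d\geq2$ and $m\geq1$, a real number $\ka>0$ and a commutative algebra $\cO$ over $\bbZ[x]=\bbZ[x_1,...,x_m]$ which is free with a basis $e_0=1,e_1,...,e_{d-1}$. Write
\[
e_ie_j=\sum_{u=0}^{d-1}c_{ij}^u(x)e_u,\qquad 1\leq i,j\leq d-1.
\]
We will work under the following two assumptions.

\begin{assumption}\label{A1}
For all $i,j$ we have $\deg c_{ij}^0\leq2\ka$ and $\deg c_{ij}^u\leq\ka$ for $u\geq1$.
\end{assumption}

\begin{assumption}\label{A2}
The ring $\cO\otimes_\bbZ\overline\bbQ$ is an integral domain.
\end{assumption}

The simplest example is the quadratic family
\begin{equation}\label{Quad family}
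\cO=\bbZ[x][\sqrt x],\qquad m=1,\quad d=2,\quad \ka=\tfrac12.
\end{equation}

For $x\in\bbZ^m$ let $\cO_x$ be the specialization of $\cO$ at $x$, and set $K_x=\cO_x\otimes\bbQ$ and $|x|=\max_i|x_i|$. For $H\geq2$ let
\[
\cX(H)=\{x\in\bbZ^m:\,|x|\leq H\text{ and }K_x\text{ is a field}\}.
\]
We denote the ring of integers of a number field $K$ by $O_K$, and for $x\in\cX(H)$ we set $D_x=D_{K_x}$ and $I_x=[O_{K_x}:\cO_x]$. We also set
\[
\rho=\ka(d-1).
\]
We will see that $D_x^{1/2}\ll H^\rho$, so that (\ref{Trivial}) bounds the sum of $h_\ell(K_x)$ over $\cX(H)$ by $O(H^{m+\rho+\ve})$. Throughout, $\ve>0$ is arbitrarily small and may change from line to line, and implied constants may depend on $\cO$ and $\ve$.

\subsection{Main results}
For an integer $\ell\geq2$ let $k_\ell$ be the least positive integer $k$ such that
\begin{equation}\label{k def}
k(k+1)(k+2)\geq2\ell^2,\qquad\text{and set}\qquad\del_\ell=\frac1{2k_\ell+1}.
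\end{equation}
Our first result is the following

\begin{theorem}\label{QuadThm}
For every integer $\ell\geq2$,
\[
\sum_{K\in\cF_2(X)}h_\ell(K)\ll_{\ell,\ve}X^{\frac32-\del_\ell+\ve}.
\]
\end{theorem}

\begin{remark}
Clearly $\del_\ell\sim2^{-4/3}\ell^{-2/3}$. We have $\del_\ell>\frac3{2\ell+2}$ if and only if $\ell\geq3k_\ell+1$. This holds for $\ell=53$, when $k_\ell=17$. It also holds for all $\ell\geq55$, since then $k=\lfloor(\ell-1)/3\rfloor\geq18$ satisfies $k(k+1)(k+2)\geq18(k+1)^2\geq2\ell^2$.
\end{remark}

For general families we will prove

\begin{theorem}\label{FamThm}
Suppose that Assumptions \ref{A1} and \ref{A2} are satisfied. Then there is a constant $c>0$, depending only on $d$ and $\ka$, such that for every integer $\ell\geq2$,
\[
\sum_{x\in\cX(H)}h_\ell(K_x)\ll_{\ell}H^{m+\rho-c\ell^{-2/3}}.
\]
\end{theorem}

Combining this with the parametrizations of rings of small rank we will derive

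\begin{theorem}\label{DiscThm}
There is an absolute constant $c>0$ such that for $d=3,4,5$ and every integer $\ell\geq2$,
\[
\sum_{K\in\cF_d(X)}h_\ell(K)\ll_\ell X^{\frac32-c\ell^{-2/3}}.
\]
\end{theorem}

\subsection{Outline of the proof of Theorems \ref{QuadThm}, \ref{FamThm} and \ref{DiscThm}}
Consider imaginary quadratic fields with $|D|\asymp X$, and fix split primes $p,q\leq Y$. We have to show that $(\fp\bar\fq)^\ell$ is rarely principal. Write $Y^{2\ell}=X^A$, let $N$ be a power of $pq$ slightly smaller than $X$, and consider the discriminants $D=D_0+Nj$, $0\leq j\leq T$.

Modulo $(pq)^\ell$ a square root of $D_0+Nj$ is a polynomial in $j$ of degree about $A$. We look for an element $\xi(j)=a_0(j)+a_1(j)\sqrt{D_0+Nj}$, where $a_0,a_1$ are integer polynomials of degree less than $n$, which lies in $(\fp\bar\fq)^\ell$ for all $j$. This costs a factor $(pq)^\ell$ for each of the first $n$ powers of $j$, and only about $X^{A^2/4}$ for all the higher powers together. When $n$ is a large multiple of $A^2$ and $T=X^{c/A^2}$, Minkowski's theorem provides such an element with $|\xi(j)|\leq (pq)^{\ell/2}X^{1/2-c}$.

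Suppose now that $(\fp\bar\fq)^\ell=(\beta_j)$. Then $\xi(j)/\beta_j$ is an algebraic integer which is too small to be irrational. It is therefore a common divisor of $a_0(j)$ and $a_1(j)$, and the divisor bound shows that this happens for only $O(X^\ve)$ values of $j$. Thus we save the smaller of $Y=X^{A/(2\ell)}$ and $T=X^{c/A^2}$, and the best choice is $A\asymp\ell^{1/3}$.

The same proof works for any family satisfying Assumptions \ref{A1} and \ref{A2}, and we will carry it out in this generality. In order to deduce Theorem \ref{DiscThm} we will show that most fields of degree $3$, $4$ or $5$ occur in such a family with a parameter $x$ of nearly the least possible size.

\section{Torsion and linked primes}\label{Sec linked}
In Sections \ref{Sec linked}--\ref{Sec sum} we assume that Assumptions \ref{A1} and \ref{A2} hold.

\subsection{First estimates}
For $a$ in a number field $K$ set $\|a\|=\max_\sig|\sig(a)|$, where $\sig$ ranges over the complex embeddings of $K$.

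\begin{lemma}\label{Gap lemma}
Let $x\in\cX(H)$. Then $\|e_i\|\ll H^\ka$ in $K_x$ for $i\geq1$, and $I_xD_x^{1/2}\ll H^\rho$. Moreover, every $a\in O_{K_x}\setminus\bbZ$ satisfies
\begin{equation}\label{Gap}
\|a\|\gg D_x^{1/2}H^{-\ka(d-2)}.
\end{equation}
\end{lemma}

\begin{proof}
Let $M=\max_{i\geq1}\|e_i\|$. The formula for $e_i^2$ and Assumption \ref{A1} give $M^2\ll H^{2\ka}+H^\ka M$, and so $M\ll H^\ka$. Hence $I_xD_x^{1/2}=|\det(\sig(e_i))|\ll H^\rho$.

If $a\in O_{K_x}\setminus\bbZ$ then $a\notin\bbQ$, so we can replace one of $e_1,...,e_{d-1}$ by $a$ and obtain a $\bbQ$-basis of $K_x$ which consists of algebraic integers. The determinant of its conjugates is at least $D_x^{1/2}$ in absolute value, and it is $O(\|a\|H^{\ka(d-2)})$.
\end{proof}

\subsection{Good primes}\label{Sec good}
By Assumption \ref{A2} both $\cO\otimes\bbQ(x)$ and $\cO\otimes\overline\bbQ(x)$ are fields. Fix $\theta\in\cO$ which generates the first of them over $\bbQ(x)$. Let $F(x,U)\in\bbZ[x][U]$ be its characteristic polynomial, and let $\Delta(x)\not=0$ be the discriminant of $F$ with respect to $U$. Then $F$ is monic of degree $d$ in $U$, it is absolutely irreducible, and
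\begin{equation}\label{Conductor}
\Delta(x)\cO\subset\bbZ[x][\theta].
\end{equation}

\begin{lemma}\label{Bertini lemma}
There exist $w\in\bbZ^m\setminus\{0\}$ and a nonzero multiple $\Phi\in\bbZ[x]$ of $\Delta$ such that, for every $y\in\bbZ^m$ and every prime $p\nmid\Phi(y)$, the polynomial $F(y+sw,U)$ is irreducible over $\bbF_p(s)$.
\end{lemma}

\begin{proof}
The hypersurface $F=0$ is geometrically irreducible and finite over affine $m$-space. By Bertini's irreducibility theorem \cite[Ch.~I, \S6]{Jo}, the preimage of a general line is geometrically irreducible (for $m=1$ there is nothing to prove). It is also reduced, since $\Delta$ does not vanish identically on a general line.

We can therefore fix $w\in\bbZ^m\setminus\{0\}$ so that $F(y+sw,U)$ is absolutely irreducible, as a polynomial in $s$ and $U$, for all $y$ in a dense Zariski open set. Then $F(x+sw,U)$ is absolutely irreducible over $\bbQ(x)$, since a factorization into factors monic in $U$ would specialize.

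By the Bertini--Noether theorem \cite[Proposition 9.4.3]{FJ}, there is a nonzero $\Phi_0\in\bbZ[x]$ such that this polynomial stays absolutely irreducible modulo every prime ideal of $\bbZ[x]$ which does not contain $\Phi_0$. We apply this to the ideals $(p,x_1-y_1,...,x_m-y_m)$ and take $\Phi=\Phi_0\Delta$.
\end{proof}

For the family (\ref{Quad family}) we take $F=U^2-x$, $w=1$ and $\Phi=4x$.

We will say that a prime $p$ is \emph{good for} $x\in\bbZ^m$ if $p\nmid\Phi(x)$ and $F(x,U)$ has a root modulo $p$. This depends only on $x$ modulo $p$. If $K_x$ is a field and $p$ is good for $x$ then $p$ is unramified in $K_x$ and
\[
O_{K_x}\otimes\bbZ_p=\cO_x\otimes\bbZ_p=\bbZ_p[U]/(F(x,U)).
\]
In this case the prime ideals above $p$ correspond to the irreducible factors of $F(x,U)$ modulo $p$, and at least one of them has degree one.

\begin{lemma}\label{Good lemma}
Let $2\leq Y\leq H^{1/3}$. Then, with $O(H^m\log Y/Y)$ exceptions, every $x\in\bbZ^m$ with $|x|\leq H$ has $\gg Y/\log Y$ good primes $p\leq Y$.
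\end{lemma}

\begin{proof}
We may assume that $Y$ is large. Let $\chi_p(x)$ be the indicator of $p$ being good for $x$, and let $g_p$ be its mean over $\bbF_p^m$. For large $p$ the polynomial $F$ is absolutely irreducible modulo $p$, so it has $p^m+O(p^{m-1/2})$ zeros in $\bbF_p^{m+1}$ by the Lang--Weil estimate \cite{LW}. At most $d$ of them lie over each $x$, and $\Phi$ has $O(p^{m-1})$ zeros in $\bbF_p^m$. Hence $g_p\geq1/(2d)$ for large $p$, and $\sum_{p\leq Y}g_p\gg Y/\log Y$.

For $p\not=q$ the function $(\chi_p-g_p)(\chi_q-g_q)$ is periodic modulo $pq$ and has mean zero, so its average over $|x|\leq H$ is $O(pq/H)$. The mean square of $\sum_{p\leq Y}(\chi_p-g_p)$ over $|x|\leq H$ is therefore
\[
\ll\pi(Y)+\pi(Y)^2Y^2/H\ll Y/\log Y,
\]
and the lemma follows from the Chebyshev inequality.
\end{proof}

\subsection{A bound for the torsion}
Let $K$ be a field of degree $d$. We call $\alpha\in K^\times$ \emph{balanced} if $|\sig(\alpha)|\geq\frac13|\Nm\alpha|^{1/d}$ for all $\sig$. The next lemma is the Ellenberg--Venkatesh argument, in essentially the form given in \cite[Proposition 2.1]{HBP} and \cite[Section 3]{KT}. We include the proof since we need the generators to be balanced.

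\begin{lemma}\label{EV lemma}
Let $\fp_1,...,\fp_P$ be distinct prime ideals of $K$, where $P\geq1$. Let $L$ be the number of pairs $(i,j)$, $i\not=j$, for which $(\fp_i\fp_j^{-1})^\ell$ has a balanced generator. Then
\[
h_\ell(K)\ll_{d,\ve}D_K^{\frac12+\ve}\Big(\frac1P+\frac L{P^2}\Big).
\]
\end{lemma}

\begin{proof}
Let $V\subset\bbR^d$ be the space of vectors $(v_\sig)$ with $v_{\bar\sig}=v_\sig$ and $\sum_\sig v_\sig=0$, equipped with the supremum norm. Define $\lambda:K^\times\to V$ by
\[
\lambda(\alpha)_\sig=\log|\sig(\alpha)|-\tfrac1d\log|\Nm\alpha|.
\]
Then $\Lambda=\lambda(O_K^\times)$ is a lattice in $V$ whose covolume is $\asymp_d R_K$, where $R_K$ is the regulator. By Northcott's theorem its nonzero vectors have norm at least $c_d$, for some $0<c_d\leq\frac12$. Taking a maximal $c_d$-separated subset of $V/\Lambda$ and comparing volumes, we can cover $V/\Lambda$ by $O_d(R_K)$ balls of radius $c_d$.

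Fix an ideal $\fb$ in each class which is an $\ell$-th power in $\Cl_K$, and write $\fp_i^\ell=\alpha_i\fb$ with the appropriate $\fb$. Label the index $i$ by this $\fb$ together with one of the balls containing $\lambda(\alpha_i)$. The number of possible labels is
\[
\ll_d|\Cl_K|R_K/h_\ell(K)\ll_{d,\ve}D_K^{\frac12+\ve}/h_\ell(K),
\]
by the class number formula. If $i$ and $j$ have the same label then, for a suitable unit $u$, the generator $\alpha=u\alpha_i/\alpha_j$ of $(\fp_i\fp_j^{-1})^\ell$ has $\lambda(\alpha)$ of norm at most $1$, and so it is balanced. By the Cauchy--Schwarz inequality, $P^2$ is at most $P+L$ times the number of labels.
\end{proof}

Let $x\in\cX(H)$ and let $p\not=q$ be primes. We will say that $(p,q)$ is \emph{$\ell$-linked at $x$} if $p$ and $q$ are good for $x$ and there are prime ideals $\fp|p$ and $\fq|q$ of degree one in $K_x$ such that $(\fp\fq^{-1})^\ell$ has a balanced generator. Multiplying by $q^\ell$, this means that there is a balanced $\beta\in O_{K_x}$ with
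\begin{equation}\label{Beta}
\beta O_{K_x}=\fa^\ell,\qquad\text{where }\ \fa=\fp\cdot(q\fq^{-1})\ \text{ has norm }\ pq^{d-1}.
\end{equation}

\section{Linked primes along progressions}\label{Sec prog}
\subsection{An index estimate}
We will need the following bound on the cost of a congruence between power series.

\begin{lemma}\label{Index lemma}
Let $r$ be a prime and let $\ell,k,n,N$ be positive integers with $r^k|N$. Let $\psi_0\in\bbZ_r$ and $\psi_1,...,\psi_{d-1}\in\bbZ_r[[s]]$. In the group of $d$-tuples $(a_0,...,a_{d-1})$ of polynomials in $\bbZ[t]$ of degree less than $n$, the subgroup defined by
\begin{equation}\label{Congruence}
a_0(t)\psi_0+\sum_{i=1}^{d-1}a_i(t)\psi_i(Nt)\in r^\ell\bbZ_r[[t]]
\end{equation}
has index at most $r^{\ell n+\gamma}$, where
\begin{equation}\label{Gamma}
\gamma=\frac{(d-1)\ell^2}{2dk}.
\end{equation}
\end{lemma}

\begin{proof}
Set $b=d-1$ and write $a_i(t)=\sum_{u<n}a_{i,u}t^u$. The index is the number of values modulo $r^\ell$ of the series in (\ref{Congruence}). Its first $n$ coefficients take at most $r^{\ell n}$ values.

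For $v\geq1$, the coefficient of $t^{n-1+v}$ is a linear form in the variables $a_{i,n-1-u}$, where $1\leq i\leq b$ and $0\leq u<n$. The coefficient of $a_{i,n-1-u}$ in this form is divisible by $N^{u+v}$. In particular only the forms with $v\leq\ell$ matter. Let $M$ be their $\ell\times bn$ matrix, with entries in $\bbZ_r$. Each value of $u$ occurs in $b$ columns, so every $h\times h$ minor of $M$ is divisible by $N^{\mu(h)}$, where
\[
\mu(h)=\sum_{v=1}^hv+\sum_{i=0}^{h-1}\Big\lfloor\frac ib\Big\rfloor.
\]
If $h_0\in[0,b)$ is the remainder of $h$ modulo $b$ then a direct computation gives
\[
\mu(h)=\frac{h^2}2+\frac{h^2}{2b}+\frac{h_0(b-h_0)}{2b}\geq\frac{dh^2}{2(d-1)}.
\]

Let $r^{s_1},...,r^{s_h}$ be those elementary divisors of $M$ whose exponents are less than $\ell$. Their product generates the ideal of $h\times h$ minors, so $s_1+...+s_h\geq k\mu(h)$. The image of $M$ modulo $r^\ell$ thus has $r^e$ elements, where
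\[
e=\sum_{i=1}^h(\ell-s_i)\leq\ell h-\frac{kd}{2(d-1)}h^2\leq\gamma.\qedhere
\]
\end{proof}

\subsection{The main estimate}
In the next proposition it is important that the constants do not depend on $\ell,k,p$ and $q$.

\begin{proposition}\label{Main prop}
For every integer $n\geq1$ there is a constant $c_0=c_0(\cO,n)>0$ with the following property. Let $H\geq2$, $A\geq1$ and $G>0$, let $\ell,k,T$ be positive integers, and let $p\not=q$ be primes with $(pq)^\ell\leq H^A$. Set $N=(pq)^k$ and $B=GH^{-\ka(d-2)}$, and suppose that
\begin{equation}\label{Main cond}
H^{\rho n}\,T^{dn(n-1)/2}\,(pq^{d-1})^{\gamma}\leq(c_0B)^{dn},
\end{equation}
where $\gamma$ is given by (\ref{Gamma}). Let $Z$ be the set of $x\in\cX(H)$ with $D_x^{1/2}\geq G$ at which $(p,q)$ is $\ell$-linked. Then for every $y\in\bbZ^m$,
\begin{equation}\label{Prog bound}
\sum_{\substack{0\leq j\leq T\\ y+jNw\in Z}}\frac1{I_{y+jNw}}\ll_{n,A}H^\ve.
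\end{equation}
If, in addition, $NT\leq H$ then
\begin{equation}\label{Box bound}
\sum_{x\in Z}\frac1{I_x}\ll_{n,A}\frac{H^{m+\ve}}T.
\end{equation}
\end{proposition}

\begin{proof}
Every $x\in Z$ can be written as $y+jNw$, $0\leq j\leq T$, in exactly $T+1$ ways, and when $NT\leq H$ all these $y$'s satisfy $|y|\ll H$. Therefore (\ref{Box bound}) follows by summing (\ref{Prog bound}) over $y$, and it remains to prove (\ref{Prog bound}).

Set $x^{(j)}=y+jNw$, and let $J$ be the set of $j\in[0,T]$ with $x^{(j)}\in Z$. We may assume that $J$ is not empty. Then $p$ and $q$ do not divide $\Phi(y)$, and $B\ll H^\ka$ by Lemma \ref{Gap lemma}. For $j\in J$ we abbreviate $K_j=K_{x^{(j)}}$ and $I_j=I_{x^{(j)}}$, and we choose $\fp_j,\fq_j,\fa_j$ and $\beta_j$ as in (\ref{Beta}).

Since $x^{(j)}\equiv y\pmod{pq}$, the ideal $\fp_j$ corresponds to a monic linear factor $f_p$ of $F(y,U)$ modulo $p$, and $q\fq_j^{-1}$ corresponds to a monic factor $f_q$ of degree $d-1$ of $F(y,U)$ modulo $q$. There are at most $d^2$ pairs $(f_p,f_q)$, so after splitting $J$ we may assume that this pair does not depend on $j$. Set
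\[
\cN=pq^{d-1}\quad\text{and}\quad Q=\cN^{\ell/d},
\]
so that $|\Nm\beta_j|=Q^d$ and $|\sig(\beta_j)|\geq Q/3$ for all $\sig$.

\smallskip
\emph{Step 1: a lattice of polynomial elements of $\fa_j^\ell$.}
Let $r\in\{p,q\}$, and regard $\bbZ_r[[s]]$ as a $\bbZ[x]$-algebra by means of $x\mapsto y+sw$. Since $\Delta(y+sw)$ is a unit in this ring, (\ref{Conductor}) gives
\[
\cO\otimes\bbZ_r[[s]]=\bbZ_r[[s]][U]/(F(y+sw,U)).
\]
The polynomial $F(y,U)$ is separable modulo $r$, so by Hensel's lemma $f_r$ lifts to a monic factor $\tilde f_r(s,U)$ of $F(y+sw,U)$ over $\bbZ_r[[s]]$. Reducing modulo $\tilde f_r$ and taking the coefficients of $1,U,...,U^{\deg f_r-1}$, we obtain $\deg f_r$ linear forms $\psi:\cO\to\bbZ_r[[s]]$. Each of them has $\psi(e_0)\in\{0,1\}$.

We can substitute $s=Nj$, since $r|N$. For $j\in J$ the ring $\bbZ_r[U]/(\tilde f_r(Nj,U))$ is the product of the completions of $O_{K_j}$ at the primes above $r$ which divide $\fa_j$, and these primes are unramified. Consequently, if the integers $a_0,...,a_{d-1}$ satisfy
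\[
\sum_ia_i\,\psi(e_i)(Nj)\equiv0\pmod{r^\ell}
\]
for both values of $r$ and all the corresponding forms $\psi$, then $\sum_ia_ie_i\in\fa_j^\ell$.

Consider now the expressions
\[
\xi(t)=\sum_{i=0}^{d-1}a_i(t)e_i,\qquad a_i(t)=\sum_{u=0}^{n-1}a_{i,u}t^u\in\bbZ[t],
\]
where $\xi(j)$ is regarded as an element of $\cO_{x^{(j)}}$. Let $\cL\subset\bbZ^{dn}$ be the lattice of vectors $(a_{i,u})$ for which (\ref{Congruence}) holds with $\psi_i=\psi(e_i)$, for the one form $\psi$ attached to $p$ and for the $d-1$ forms attached to $q$. For such vectors $\xi(j)\in\fa_j^\ell$ for all $j\in J$. By Lemma \ref{Index lemma},
\begin{equation}\label{Index}
[\bbZ^{dn}:\cL]\leq\cN^{\ell n+\gamma}=Q^{dn}\cN^\gamma.
\end{equation}

\smallskip
\emph{Step 2: a short vector.}
The box
\[
|a_{0,u}|\leq c_0QBT^{-u},\qquad|a_{i,u}|\leq c_0QBH^{-\ka}T^{-u}\quad(1\leq i<d),\qquad 0\leq u<n,
\]
has volume $2^{dn}(c_0QB)^{dn}H^{-\rho n}T^{-dn(n-1)/2}$. By (\ref{Main cond}) and (\ref{Index}) this is at least $2^{dn}[\bbZ^{dn}:\cL]$. By Minkowski's theorem the box contains a nonzero point of $\cL$, and we fix the corresponding $\xi(t)$.

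Let $j\in J$. Lemma \ref{Gap lemma} gives $\|\xi(j)\|\ll nc_0QB$. Since $\xi(j)\in\fa_j^\ell=\beta_jO_{K_j}$, the quotient $\xi(j)/\beta_j$ is an algebraic integer, and
\[
\|\xi(j)/\beta_j\|\ll nc_0B.
\]
On the other hand, (\ref{Gap}) shows that $\|a\|\gg B$ for all $a\in O_{K_j}\setminus\bbZ$. The implied constants here depend only on $\cO$. Choosing $c_0$ sufficiently small we conclude that
\begin{equation}\label{Proportional}
\xi(j)\in\bbZ\beta_j\qquad\text{for all }j\in J.
\end{equation}

\smallskip
\emph{Step 3: the factors of proportionality.}
In this step $O(1)$ may depend on $n$ and $A$. Let $g\in\bbZ[t]$ be the greatest common divisor of $a_0,...,a_{d-1}$, and write
\[
b_i=a_i/g\in\bbZ[t],\qquad\eta(t)=\sum_ib_i(t)e_i.
\]
The coefficients of the $a_i$'s are $\ll H^{A+\ka}$, so those of their factors $b_i$ are $\ll H^{O(1)}$. The $b_i$'s are coprime in $\bbQ[t]$, so there is an identity $\sum_iv_ib_i=1$ with $v_i\in\bbQ[t]$ of degree less than $n$. Solving for the coefficients of the $v_i$'s by Cramer's rule, we find an integer $E$ with
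\begin{equation}\label{Bezout}
1\leq E\ll H^{O(1)},\qquad E\in b_0\bbZ[t]+...+b_{d-1}\bbZ[t].
\end{equation}

We remove from $J$ the zeros of $g$, which contribute less than $n$ to (\ref{Prog bound}), and we may still assume that $J$ is not empty. For $j\in J$ we have $\eta(j)\not=0$ by (\ref{Bezout}), and so (\ref{Proportional}) gives
\[
\eta(j)=z_j\beta_j,\qquad z_j\in\bbQ^\times.
\]
The ideal $\fa_j$ is supported above $p$ and $q$, and it misses at least one prime above each of them. Hence $\beta_j$ is not divisible in $O_{K_j}$ by any rational prime. Since $\eta(j)\in O_{K_j}$, it follows that $z_j\in\bbZ$. Moreover $I_j\beta_j\in\cO_{x^{(j)}}$, so $z_j$ divides $I_jb_i(j)$ for all $i$. By (\ref{Bezout}),
\begin{equation}\label{Divides}
z_j\,|\,I_jE.
\end{equation}

Let $\Psi(t)\in\bbZ[t]$ be the norm of $\eta(t)$, that is, the determinant of multiplication by $\eta(t)$ on $\cO\otimes\bbZ[t]$, where $x\mapsto y+tNw$. Its degree is $O(1)$, and
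\begin{equation}\label{Norm eq}
\Psi(j)=\pm z_j^d\,Q^d\qquad(j\in J).
\end{equation}
We will show in Step 4 that $\Psi$ is not constant. Granting this, (\ref{Divides}) and (\ref{Norm eq}) show that for each $I$ there are $O(\tau(IE))$ indices $j\in J$ with $I_j=I$, where $\tau$ is the divisor function. Since $I_j\ll H^\rho$, we obtain
\[
\sum_{j\in J}\frac1{I_j}\ll\sum_{I\ll H^\rho}\frac{\tau(IE)}I\ll H^\ve,
\]
which is (\ref{Prog bound}).

\smallskip
\emph{Step 4: the norm is not constant.}
Suppose that $\Psi$ is constant. Choose $c\in\bbQ^\times$ so that the coordinates of $\eta^*(s)=c\,\eta(s/N)$ lie in $\bbZ[s]$ and are not all zero modulo $p$. We regard $\eta^*$ as an element of $\cO\otimes\bbZ[s]$, where $x\mapsto y+sw$. Its norm is the constant $c^d\Psi\in\bbZ$.

Since $p\nmid\Phi(y)$, it follows from (\ref{Conductor}) and Lemma \ref{Bertini lemma} that
\[
\cO\otimes\bbF_p(s)=\bbF_p(s)[U]/(F(y+sw,U))
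\]
is a field. The image of $\eta^*$ in this field is nonzero, and so $p\nmid c^d\Psi$.

Now take any $j\in J$. Then $\eta^*(Nj)=cz_j\beta_j$ is an algebraic integer whose norm is prime to $p$, so its valuation at every prime of $K_j$ above $p$ is zero. As $p$ is unramified, $\beta_j$ has the same valuation at all of these primes. But its valuation is $\ell$ at $\fp_j$ and $0$ at the other primes above $p$, and there is at least one other prime because $\fp_j$ has degree one and $d\geq2$. This contradiction completes the proof.
\end{proof}

\section{Summation over the family}\label{Sec sum}
From now on the implied constants may also depend on $\ell$, except in Section \ref{Sec exponent}.

\subsection{A general inequality}
The results of Sections \ref{Sec linked} and \ref{Sec prog} combine into the following

\begin{proposition}\label{Sum prop}
Fix positive integers $\ell,k,n$, and let $c_0=c_0(\cO,n)$. Suppose that $G>0$, that $2\leq Y\leq H^{1/(2k+1)}$ and that
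\begin{equation}\label{Sum cond}
H^{\rho n}\,Y^{\frac{dn(n-1)}2+\frac{(d-1)\ell^2}{2k}}\leq\big(c_0GH^{-\ka(d-2)}\big)^{dn}.
\end{equation}
Then
\[
\sum_{\substack{x\in\cX(H)\\ D_x^{1/2}\geq G}}h_\ell(K_x)\ll_{k,n}\frac{H^{m+\rho+\ve}}Y.
\]
\end{proposition}

\begin{proof}
Note that $Y\leq H^{1/3}$. By (\ref{Trivial}) and Lemma \ref{Gap lemma}, the exceptional points of Lemma \ref{Good lemma} contribute $O(H^{m+\rho+\ve}/Y)$. For any other $x$, choose one prime ideal of degree one above each good prime $p\leq Y$. Lemmas \ref{EV lemma} and \ref{Gap lemma} give
\begin{equation}\label{Pointwise}
h_\ell(K_x)\ll\frac{H^{\rho+\ve}}{I_x}\Big(\frac1Y+\frac{L(x)}{Y^2}\Big),
\end{equation}
where $L(x)$ is the number of pairs of distinct primes $p,q\leq Y$ which are $\ell$-linked at $x$.

Set $T=\lfloor Y\rfloor$. For all such $p,q$ we have $(pq)^kT\leq Y^{2k+1}\leq H$ and $(pq)^\ell\leq H^\ell$. Moreover $pq^{d-1}\leq Y^d$, so (\ref{Main cond}) follows from (\ref{Sum cond}). Applying (\ref{Box bound}) to each pair, with $A=\ell$, we obtain
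\[
\sum_{\substack{x\in\cX(H)\\ D_x^{1/2}\geq G}}\frac{L(x)}{I_x}\ll Y^2\cdot\frac{H^{m+\ve}}Y.
\]
The proposition follows by summing (\ref{Pointwise}).
\end{proof}

\subsection{Quadratic fields: proof of Theorem \ref{QuadThm}}
It is enough to consider the fundamental discriminants $D$ with $H/2<|D|\leq H$, where $H$ is large, and then to sum dyadically. We use the family (\ref{Quad family}) with $x=D$, so that $K_x=\bbQ(\sqrt D)$ and $\rho=\frac12$, and we take $G=(H/2)^{1/2}$. Set
\[
k=k_\ell,\qquad n=\lfloor k/2\rfloor+1,\qquad Y=c_1H^{1/(2k+1)},
\]
where $0<c_1\leq1$ is a constant. Condition (\ref{Sum cond}) becomes
\[
Y^{n(n-1)+\ell^2/(2k)}\leq(c_0^2/2)^nH^{n/2}.
\]
This holds for a sufficiently small $c_1$ provided that $n(n-1)+\frac{\ell^2}{2k}\leq\frac{n(2k+1)}2$, that is, provided that
\[
\frac{\ell^2}{2k}\leq n\Big(k+\frac32-n\Big).
\]
For both parities of $k$ the right hand side equals $(k+1)(k+2)/4$, and so this is exactly the inequality in (\ref{k def}). Proposition \ref{Sum prop} now gives the bound $O(H^{\frac32-\del_\ell+\ve})$.\qed

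\subsection{General families: proof of Theorem \ref{FamThm}}
We may assume that $H$ is large. Set
\[
C=\lfloor d/\ka\rfloor+1,\quad n=\lceil\ell^{2/3}\rceil,\quad k=Cn,\quad Y=H^{1/(2k+1)},\quad G=H^\rho/Y.
\]
By (\ref{Trivial}), the points with $D_x^{1/2}<G$ contribute $O(H^{m+\rho+\ve}/Y)$. Since $GH^{-\ka(d-2)}=H^\ka/Y$, condition (\ref{Sum cond}) becomes
\[
Y^{\frac{dn(n+1)}2+\frac{(d-1)\ell^2}{2k}}\leq c_0^{dn}H^{\ka n}.
\]
As $\ell^2\leq n^3$ and $k\geq n$, the exponent on the left is at most $2dn^2$. The left hand side is therefore at most $H^{dn/C}$, and the condition holds for large $H$ because $d/C<\ka$.

By Proposition \ref{Sum prop}, the remaining points also contribute $O(H^{m+\rho+\ve}/Y)$. Finally $2k+1\leq5C\ell^{2/3}$, and the theorem follows with $c=1/(6C)$.\qed

\section{Fields of degree three, four and five}
\subsection{The parametrizations}\label{Sec param}
For $d=3,4,5$ we identify $\bbZ^m$ with the lattice of integral binary cubic forms, pairs of ternary quadratic forms, or quadruples of alternating $5\times5$ matrices, respectively. It is acted on by $\Gamma=\mathrm{GL}_2(\bbZ)$, $\mathrm{GL}_2(\bbZ)\times\mathrm{SL}_3(\bbZ)$ or $\mathrm{GL}_4(\bbZ)\times\mathrm{SL}_5(\bbZ)$. The explicit multiplication tables of Delone and Faddeev (see \cite[Section 2]{BST}) and of Bhargava \cite{Bh1}, \cite{Bh3} define a $\bbZ[x]$-algebra $\cO$ which satisfies Assumption \ref{A1}, with
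\[
(d,m,\ka)=(3,4,1),\quad(4,12,2),\quad(5,40,5).
\]
The isomorphism class of $\cO_x$ depends only on the $\Gamma$-orbit of $x$, and the ring of integers of every field of degree $d$ is isomorphic to some $\cO_x$. The discriminant $\disc(x)$ of $\cO_x$ is a form of degree $m=2\rho$.

Assumption \ref{A2} holds as well. Indeed, some $K_x$ is an $S_d$-field, so the \'etale algebra $\cO\otimes\bbQ(x)$ has Galois group $S_d$. Its Galois group over $\overline\bbQ(x)$ is a normal subgroup of $S_d$. If this subgroup were trivial then $\disc(x)$ would be a constant multiple of a square in $\bbQ[x]$, which is impossible since it takes both signs. A nontrivial normal subgroup of $S_d$ is transitive, so $\cO\otimes\overline\bbQ(x)$ is a field, and $\cO\otimes\overline\bbQ$ is a subring of it.

\subsection{Small representatives: proof of Theorem \ref{DiscThm}}
We will use the following facts from Bhargava's averaging method, see \cite[Section 5]{BST}, \cite[Section 2]{Bh2} and \cite[Section 2]{Bh4}. There are a compact set $\cB\subset\bbR^m$, on which $|\disc|\geq1$, and a fundamental domain $\mathfrak F$ for $\Gamma$ in the corresponding real group, contained in a Siegel set, with the following properties.

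\smallskip
(a) Let $S$ be a $\Gamma$-invariant set of points $x\in\bbZ^m$ for which $K_x$ is an $S_d$-field. Then the number of orbits in $S$ with $|\disc|<X$ is
\begin{equation}\label{Averaging}
\ll\int_{\mathfrak F}\big|\{x\in S\cap g\cB:\,|\disc(x)|<X\}\big|\,dg.
\end{equation}

(b) An element $g\in\mathfrak F$ is described by a scalar $\lambda>0$, by torus coordinates $s_1,...,s_\nu\gg1$ and by coordinates which range over a compact set. After integrating out the latter, the Haar measure is $\ll\prod_is_i^{-\mu_i}\,d^\times s\,d^\times\lambda$ with all $\mu_i\geq1$. On $g\cB$ we have $|\disc|\asymp\lambda^m$ and $|x_i|\ll\lambda\omega_i(s)$. Here the $\omega_i$'s are monomials in $s_1^{\pm1},...,s_\nu^{\pm1}$ with $\prod_i\omega_i=1$, and the coordinates are numbered so that $\omega_1\ll\omega_i$ for all $i$.

(c) The points with $x_1=0$ contribute $O(X^{39/40})$ to (\ref{Averaging}). For $d=3$ there are no such points in $S$, since the form would be reducible. For $d=4$ and $d=5$ this is \cite[Lemma 11]{Bh2} and \cite[Lemma 11]{Bh4}, with the exponents $11/12$ and $39/40$.

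\begin{lemma}\label{Cusp lemma}
There is an absolute constant $c_2>0$ such that the following holds for $d=3,4,5$ and $0<\zeta\leq1$. For all but $O(X^{1-c_2\zeta})$ fields $K\in\cF_d(X)$ there is a point $x\in\bbZ^m$ with $K_x\cong K$ and $|x|\leq X^{\frac1m+\zeta}$.
\end{lemma}

\begin{proof}
Let $S$ be the set of all $x$ for which $\cO_x$ is isomorphic to the ring of integers of an exceptional field. Each exceptional field gives at least one orbit in $S$, and every $x\in S$ has $|x|>X^{\frac1m+\zeta}$. We apply (\ref{Averaging}) with $2X$ in place of $X$. By (c), it is enough to estimate the contribution of the points with $x_1\not=0$.

Suppose that $g\cB$ contains such a point of $S$. Then $\lambda\ll X^{1/m}$ and $\lambda\omega_1(s)\gg1$. Hence all the sides of the box in (b) are $\gg1$, and it contains $O(\lambda^m)$ lattice points. Moreover $\lambda\omega_i(s)\gg X^{\frac1m+\zeta}$ for some $i$. This forces $\omega_i(s)\gg X^\zeta$, and therefore $\max_is_i\gg X^{\zeta/C}$ for an absolute constant $C$. By (b), the integral of $\lambda^m$ over all these $g$ is $O(X^{1-\zeta/C})$. We can thus take $c_2=\min(1/C,1/40)$.
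\end{proof}

Now let $c_3\in(0,1)$ be a constant for which Theorem \ref{FamThm} holds for the three families of Section \ref{Sec param}, and set
\[
\zeta=\frac{c_3\ell^{-2/3}}{3m^2},\qquad H=X^{\frac1m+\zeta}.
\]
By (\ref{Trivial}), the exceptional fields of Lemma \ref{Cusp lemma} contribute $O(X^{\frac32-c_2\zeta+\ve})$. Every other field is isomorphic to $K_x$ for some $x\in\cX(H)$. Since $m+\rho=3m/2$, Theorem \ref{FamThm} bounds their contribution by a constant multiple of
\[
H^{\frac{3m}2-c_3\ell^{-2/3}}\leq X^{\frac32+\frac{3m\zeta}2-\frac{c_3\ell^{-2/3}}m}=X^{\frac32-\frac{c_3\ell^{-2/3}}{2m}}.
\]
This completes the proof of Theorem \ref{DiscThm}.\qed

\section{Applications}\label{Applications}
\subsection{Polynomials of bounded height}
For $d\geq6$ the order of magnitude of $|\cF_d(X)|$ plays no role if we order the fields by the heights of defining polynomials. In this ordering the trivial bound for the sum below is $O(H^{2d+\ve})$.

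\begin{corollary}
For every $d\geq2$ there is a constant $c_d>0$ such that for all $\ell\geq2$,
\[
\sum_fh_\ell\big(\bbQ[U]/(f)\big)\ll_{d,\ell}H^{2d-c_d\ell^{-2/3}},
\]
where $f$ ranges over the irreducible polynomials of degree $d$ whose coefficients are integers in $[-H,H]$.
\end{corollary}

\begin{proof}
Let $\omega$ be a root of the generic polynomial $f=x_0U^d+x_1U^{d-1}+...+x_d$. Set $e_0=1$ and $e_i=x_0\omega^i+...+x_{i-1}\omega$ for $1\leq i<d$. These elements span a $\bbZ[x]$-algebra $\cO$ whose structure constants $c_{ij}^u$ are linear for $u\geq1$ and quadratic for $u=0$ (see \cite{Na}). Assumption \ref{A1} thus holds with $\ka=1$, and Assumption \ref{A2} holds since $f$ is irreducible over $\overline\bbQ(x)$. When $x_0\not=0$ we have $K_x=\bbQ[U]/(f)$. We apply Theorem \ref{FamThm} with $m=d+1$ and $\rho=d-1$.
\end{proof}

\subsection{Dihedral fields}
Let $\ell$ be an odd prime. Let $N_\ell(X)$ and $N_{2\ell}(X)$ be the numbers of fields of degrees $\ell$ and $2\ell$, respectively, with absolute discriminant at most $X$, whose normal closure has the dihedral group of order $2\ell$ as its Galois group. The following bounds were proved in \cite{KT} with $\frac1{\ell+1}$ in place of $\del_\ell$, and (\ref{Record}) yields them with $\frac3{2\ell+2}$.

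\begin{corollary}
For every odd prime $\ell$,
\[
N_\ell(X)\ll_{\ell,\ve}X^{\frac{3-2\del_\ell}{\ell-1}+\ve}\qquad\text{and}\qquad N_{2\ell}(X)\ll_{\ell,\ve}X^{\frac{3-2\del_\ell}{2\ell}+\ve}.
\]
\end{corollary}

\begin{proof}
By the class field theory estimates of Kl\"uners \cite{Kl}, each of the two counts is $\ll X^\ve\sum h_\ell(K)$. Here the sum is over the pairs of a quadratic field $K$ and an integer $b\geq1$ with $D_K^{(\ell-1)/2}b^{\ell-1}\leq X$ in the first case, and with $D_K^\ell b^{2(\ell-1)}\leq X$ in the second. We apply Theorem \ref{QuadThm} for each $b$. The resulting sums over $b$ converge, since $\del_\ell\leq\frac13$ and $\ell\geq3$.
\end{proof}

\subsection{Exponents of class groups}\label{Sec exponent}
Let $e(D)$ be the exponent of the class group of the imaginary quadratic field of discriminant $D$. The bound $e(D)\gg\log|D|/\log\log|D|$ was proved under GRH in \cite{BK} and \cite{We}, and unconditionally for almost all $D$ in \cite{Pa}. These results rest on the fact that a small power of a split prime ideal cannot be principal, and this argument does not go beyond a constant multiple of $\log|D|$. The uniformity of Proposition \ref{Main prop} gives the following analogue of the theorem of Diao \cite{Di} on fundamental units.

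\begin{corollary}
For every $A>0$, the negative fundamental discriminants $D$ with $e(D)\leq A\log|D|$ have density zero.
\end{corollary}

\begin{proof}
Fix distinct odd primes $p,q$. We first count the discriminants with $H/2<|D|\leq H$ and $e(D)\leq A\log H$ for which $p$ and $q$ split. All nonzero elements of an imaginary quadratic field are balanced. Hence, in the family (\ref{Quad family}), the pair $(p,q)$ is $\ell$-linked at $x=D$ for $\ell=e(D)$. Note also that $I_x=2$.

Let $H$ be large and fix $\ell\leq A\log H$, so that $(pq)^\ell\leq H^{A\log(pq)}$. Set
\[
k=\Big\lfloor\frac{\log H}{2\log(pq)}\Big\rfloor,\qquad A'=(A\log(pq))^2,\qquad n=\lceil4A'\rceil+1,\qquad T=\lfloor H^{1/(4n)}\rfloor.
\]
Then $(pq)^kT\leq H$ and $(pq)^{\gamma}=(pq)^{\ell^2/(4k)}\leq H^{A'}\leq H^{n/4}$. The left hand side of (\ref{Main cond}) is therefore at most $H^{n-1/4}$, and (\ref{Main cond}) holds with $G=B=(H/2)^{1/2}$. Summing (\ref{Box bound}) over $\ell$, we find that there are $O(H^{1-1/(4n)+\ve})$ such discriminants, where the constant depends only on $A,p,q$ and $\ve$.

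It follows that for every fixed $P$ the discriminants with $e(D)\leq A\log|D|$, for which at least two odd primes $p\leq P$ split, have density zero. By the Chinese remainder theorem, the integers which are nonzero squares modulo at most one odd prime $p\leq P$ have a density which tends to $0$ as $P\to\infty$. This completes the proof.
\end{proof}

\end{document}
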